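# The closed ideals of the Toeplitz algebra and localization to support sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all closed two-sided ideals of the C\*-algebra generated by the Toeplitz operators with bounded symbols on $H^2$. The ideals inside the commutator ideal correspond bijectively to Douglas algebras, and every quotient is faithfully represented on Hoffman's abstract Hardy spaces. The essential norm of any operator generated by Toeplitz, Hankel, truncated and dual truncated Toeplitz operators with bounded symbols is the supremum of its norms on support sets. This carries out the localization proposed by Douglas. We deduce that local Toeplitz operators have connected spectrum, and we prove a corona theorem for states of the Toeplitz algebra. We also answer a question of Sarason by constructing a set of antisymmetry for $H^\infty+C$ that lies in no support set.

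## 1. Introduction

Let $P$ be the orthogonal projection of $L^2=L^2(\mathbb T)$ onto $H^2$. Identify $f\in L^\infty$ with multiplication by $f$, and put $T_f=PfP$ and $H_f=(I-P)fP$. Let $\mathcal S$ be the C\*-algebra generated by $P$ and $L^\infty$. Then $\mathcal T=P\mathcal SP$ is the Toeplitz algebra on $H^2$. We write $\mathcal C$ for its commutator ideal. *Ideal* always means closed two-sided ideal.

For an inner function $u$, let $\Pi_u=P-uP\bar u$ be the projection onto $H^2\ominus uH^2$. The truncated Toeplitz operators $\Pi_uf\Pi_u$ and the dual truncated Toeplitz operators $D_f=(I-\Pi_u)f(I-\Pi_u)$ belong to $\mathcal S$.

Let $M\supset\mathbb D$ be the maximal ideal space of $H^\infty$, and let $X\subset M$ be that of $L^\infty=C(X)$. Each $m\in M$ has a unique representing measure $\mu_m$ on $X$, with closed support $S_m$. The sets $S_m$ with $m\notin\mathbb D$ are the *support sets*. Let $H^p(m)$ be the closure of $H^\infty$ in $L^p(\mu_m)$, and let $P_m$ be the projection of $L^2(\mu_m)$ onto $H^2(m)$. For closed $E\subset X$, put
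$$\widehat E=\{m\in M:S_m\subset E\},$$
and let $\mathcal J(E)$ be the ideal of $\mathcal T$ generated by $\{T_f:f|_E=0\}$.

### Previous results

Axler, Chang and Sarason [2] and Volberg [19] proved that $H_f^*H_g$ is compact if and only if $f$ or $g$ is analytic on each support set. Criteria of this kind have since been found one expression at a time. Examples are commutators of Toeplitz operators (Gorkin–Zheng [11]), commutators and semicommutators of dual truncated Toeplitz operators (Wang–Zhao–Zheng [21]), Hankel–Toeplitz products (Chu [4], Gu–Li–Ma [12]), and semicommutators of singular integral operators (Wang [20]).

The most general tool has been the theorem of Guo and Zheng [13]. With $\phi_z(w)=(z-w)/(1-\bar zw)$, a *finite* sum $T$ of finite products of Toeplitz operators is Toeplitz plus compact if and only if
$$\|T-T_{\phi_z}^*TT_{\phi_z}\|\to0\qquad(|z|\to1).\tag{1.1}$$
We show in Section 8 that this criterion is false in the closed algebra $\mathcal T$. On the Bergman space, compactness in the closed Toeplitz algebra was characterized by Suárez [18].

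General localization theorems for $\mathcal T$ were known over larger sets $E$: the level sets of $QC=(H^\infty+C)\cap\overline{(H^\infty+C)}$ (Douglas [8]) and the maximal antisymmetric sets of $H^\infty+C$ (Axler [1]; see also [5]). There the *local Toeplitz operator* is the coset $T_\varphi+\mathcal J(E)$.

In the 1978 Leningrad problem collection, Douglas [9] proposed that the ultimate localization should be to the spaces $H^2(m)$. He also conjectured that local Toeplitz operators have connected spectrum, and that a corona theorem holds for states of $\mathcal T$. In the same collection, Sarason [17] asked whether every set of antisymmetry for $H^\infty+C$ lies in a support set. These problems are paraphrased from memory, and the precise forms settled here are stated below. I know of no earlier solutions.

### New results

Proposition 2.1 provides, for each $m\in M$, a representation $\pi_m$ of $\mathcal S$ on $L^2(\mu_m)$ with $\pi_m(f)=f$ and $\pi_m(P)=P_m$. It restricts to a representation of $\mathcal T$ on $H^2(m)$. For an ideal $J$ of $\mathcal T$, put
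$$Z(J)=\{m\in M:\pi_m(J)=0\}.$$
Call $Y\subset M$ *saturated* if $\widehat{S_y}\subset Y$ for every $y\in Y$. A *Douglas algebra* is a closed algebra $B$ with $H^\infty\subset B\subset L^\infty$. Its maximal ideal space $M(B)$ is a subset of $M$.

**Theorem A.** *The map $J\mapsto Z(J)$ is an inclusion-reversing bijection from the ideals of $\mathcal T$ onto the closed saturated subsets of $M$. Moreover:*

1. *$\|T+J\|=\sup_{m\in Z(J)}\|\pi_m(T)\|$ for all $T\in\mathcal T$.*
2. *Every ideal is generated by the Toeplitz operators it contains together with the projections $\Pi_b$ it contains, where $b$ is an interpolating Blaschke product.*
3. *Let $\mathcal C(B)$ be the ideal generated by $\{H_f^*H_f:f\in B\}$. Then $B\mapsto\mathcal C(B)$ is a bijection from the Douglas algebras onto the ideals contained in $\mathcal C$, and $Z(\mathcal C(B))=M(B)$.*
4. *The kernel of $\pi_m$ on $\mathcal T$ is $\mathcal J(S_m)$.*

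Parts 2 and 3 are a noncommutative Chang–Marshall theorem. Let $k_z(w)=(1-|z|^2)^{1/2}/(1-\bar zw)$.

**Theorem B.** *For every $T\in\mathcal S$,*
$$\|T\|_{\rm ess}=\sup_{m\in M\setminus\mathbb D}\|\pi_m(T)\|.$$
*The operator $T$ is compact if and only if $\|T(hk_z)\|\to0$ as $|z|\to1$ for each $h\in L^\infty$. It is Fredholm if and only if the operators $\pi_m(T)$, $m\notin\mathbb D$, have uniformly bounded inverses.*

Thus any expression in these operators, or any norm limit of such expressions, is compact exactly when it vanishes on every support set. For example, for the commutator studied in [21],
$$\|[D_f,D_g]\|_{\rm ess}=\sup_{m\notin\mathbb D}\|[D^m_f,D^m_g]\|,$$
where $D_f^m$ is the compression of $f$ to the orthogonal complement of $H^2(m)\ominus uH^2(m)$ in $L^2(\mu_m)$.

**Theorem C.** *If $J$ is a proper ideal and $Z(J)$ is connected, then $T_\varphi+J$ has connected spectrum for every $\varphi\in L^\infty$. This applies to $J=\mathcal J(E)$ whenever $E$ is a $QC$ level set, a maximal antisymmetric set for $H^\infty+C$, or a support set.*

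If a state $\tau$ of $\mathcal T$ is multiplicative on $\{T_g:g\in H^\infty\}$, then for some $m\in M$ we have $\tau(T_f)=\int f\,d\mu_m$ for all $f\in L^\infty$. We say that $\tau$ *lies over* $m$.

**Theorem D.** *Every state of $\mathcal T$ that is multiplicative on the analytic Toeplitz operators is a weak\* limit of states lying over points of $\mathbb D$.*

A set $S\subset X$ is a *set of antisymmetry* for $H^\infty+C$ if every function of that algebra which is real on $S$ is constant on $S$.

**Theorem E.** *There is a set of antisymmetry for $H^\infty+C$ that is contained in no support set.*

So localization to support sets is strictly finer than localization to maximal antisymmetric sets.

The proof of Theorem A has three steps. First, norms in $\mathcal S$ are controlled by testing on bounded multiples of the kernels $k_z$. Second, a Fekete-point argument selects an interpolating sequence inside the set where these tests are large. Third, the paving theorem of Marcus, Spielman and Srivastava puts the corresponding projection $\Pi_b$ into the ideal generated by the operator.

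## 2. The local representations

Write $|E|$ for normalized Lebesgue measure, $\rho(z,w)=|\phi_z(w)|$, and $f(m)=\int f\,d\mu_m$. Measurable subsets of $\mathbb T$ are identified with clopen subsets of $X$. For $z\in\mathbb D$, the measure $\mu_z$ is harmonic measure, with density $|k_z|^2$. The subscript in $H_0^p(m)$ means mean zero.

A finite or infinite sequence $(z_j)$ is *$\gamma$-separated* if $\prod_{k\ne j}\rho(z_j,z_k)\ge\gamma$ for all $j$. Its Blaschke product is then called interpolating. The empty sequence is allowed.

We use the following classical facts; see [7, 10, 14].

* **(F1)** For $f\in L^\infty$, the function $m\mapsto f(m)$ is continuous on $M$. The disc is dense in $M$ (Carleson).
* **(F2)** $L^2(\mu_m)=H^2(m)\oplus\overline{H_0^2(m)}$, and $H^1(m)\cap\overline{H^1(m)}=\mathbb C$ (Hoffman). Here bars denote complex conjugation.
* **(F3)** The functions $\bar vg$, with $v$ inner and $g\in H^\infty$, are dense in $L^\infty$ (Douglas–Rudin). If $m\notin X$, some inner function vanishes at $m$ (Newman).
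* **(F4)** If $b$ is the Blaschke product of a $\gamma$-separated sequence, then
$$|b(z)|\ge c_\gamma\inf_j\rho(z,z_j),\qquad \Big\|\sum a_jk_{z_j}\Big\|^2\le C_\gamma\sum|a_j|^2,$$
and every zero of $b$ in $M$ lies in the closure of $\{z_j\}$.
* **(F5)** There is a \*-homomorphism $\sigma:\mathcal T\to L^\infty$ with $\sigma(T_f)=f$ and kernel $\mathcal C$.

By uniqueness of representing measures, $\widehat E$ is the maximal ideal space of the closure of $H^\infty|_E$ in $C(E)$.

Suppose $f_i=\bar v_ig_i$ as in (F3), and $v_1\cdots v_n$ divides the inner function $u$. Then $T_{f_1}\cdots T_{f_n}T_u=T_{f_1\cdots f_n}T_u$. By approximation,
$$\inf_{u\text{ inner}}\|(T-T_{\sigma(T)})T_u\|=0\qquad(T\in\mathcal T).\tag{2.1}$$
Since $T_u^*T_fT_u=T_f$, it follows that $T_{\sigma(T)}$ belongs to $\langle T\rangle$, the ideal of $\mathcal T$ generated by $T$.

**Proposition 2.1.** *The representations $\pi_m$ exist. For $T\in\mathcal S$ and $g,h\in L^\infty$, the function $m\mapsto\langle\pi_m(T)g,h\rangle$ is continuous on $M$. At $z\in\mathbb D$ it equals $\langle T(gk_z),hk_z\rangle$.*

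*Proof.* Let $W$ be a formal polynomial in $P$ and multipliers. Let $W_m$ be its value on $L^2(\mu_m)$, with $P_m$ in place of $P$. For $z\in\mathbb D$, the unitary $g\mapsto gk_z$ from $L^2(\mu_z)$ to $L^2$ carries $H^2(z)$ onto $H^2$. Hence it carries $W_z$ to $W$.

Fix $m$. Call a family $x_y\in L^2(\mu_y)$, $y\in M$, *continuous at $m$* if for each $\varepsilon>0$ there is $g\in L^\infty$ with $\|x_y-g\|_{L^2(\mu_y)}<\varepsilon$ on a neighbourhood of $m$. By (F1), inner products of such families are continuous at $m$.

Multipliers preserve these families, and so do the projections $P_y$. Indeed, by (F1) and (F2) we may take $g=a+\bar b$ with $a,b\in H^\infty$ and $b(m)=0$, and then $P_yg=a+\overline{b(y)}$.

Thus $y\mapsto\langle W_yg,h\rangle$ is continuous. Density of $\mathbb D$ gives $\|W_m\|\le\|W\|$. So $W\mapsto W_m$ is well defined and extends to $\mathcal S$, and continuity passes to the limit. ∎

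The same proof, with $\bar\phi_zk_z$ in place of $k_z$, gives a representation $\pi_m^0$ of $\mathcal T$ that sends $T_f$ to the compression of $f$ to $H_0^2(m)$.

By the M. Riesz theorem and conformal invariance, $|\langle P_zg,h\rangle|\le C\|g\|_{L^4(\mu_z)}\|h\|_{L^{4/3}(\mu_z)}$ for $z\in\mathbb D$. Letting $z\to m$ gives
$$\|P_mg\|_{L^4(\mu_m)}\le C\|g\|_{L^4(\mu_m)}.\tag{2.2}$$
We also have
$$\pi_m(\Pi_u)1=1-\overline{u(m)}u,\qquad\|\pi_m(\Pi_u)1\|^2=1-|u(m)|^2.\tag{2.3}$$
Together with $T_{|f|^2}\in\langle T_f\rangle$, this yields
$$\begin{aligned}\pi_m(T_f)=0&\iff f|_{S_m}=0,\\ \pi_m(\Pi_u)=0&\iff|u(m)|=1\iff u\text{ is constant on }S_m.\end{aligned}\tag{2.4}$$
In particular, $Z(\mathcal J(E))=\widehat E$.

For $T\in\mathcal S$, define the *testing function*
$$N_T(m)=\sup\{\|\pi_m(T)h\|:h\in L^\infty,\ \|h\|_\infty\le1\}.$$
On $\mathbb D$ it equals $\sup_h\|T(hk_z)\|$ and is continuous there. If $u$ is normalized so that $u(m)\ge0$, then $\|1-u\|^2_{L^2(\mu_m)}=2(1-u(m))$. The identity $\pi_m(\Pi_u)h=(1-u)P_mh+uP_m((1-\bar u)h)$ and (2.2) therefore give
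$$N_{\Pi_u}(m)\le C(1-|u(m)|)^{1/4}.\tag{2.5}$$

## 3. A testing theorem

Say that $W$ has *complexity at most $n$* if it is a sum of at most $n$ products of at most $n$ factors, each factor being $P$ or a multiplier of norm at most $n$. Then $W$ and $W^*$ have norm at most $C_n$ on $L^2$ and on $L^4$. The Nehari–Fefferman estimate $\|[P,\psi]\|\le C\|\psi\|_{BMO}$ gives
$$\|[W,\psi]\|\le C_n\|\psi\|_{BMO}\qquad(\psi\in L^\infty).\tag{3.1}$$
Let $\mathcal S(n,\varepsilon)$ be the set of $T\in\mathcal S$ within distance $\varepsilon$ of such a $W$. For each $\varepsilon>0$, we have $\mathcal S=\bigcup_n\mathcal S(n,\varepsilon)$.

**Theorem 3.1.** *There is $K=K(n,\varepsilon)$ such that every $T\in\mathcal S(n,\varepsilon)$ satisfies*
$$\|T\|\le23\varepsilon+K\sup_{z\in\mathbb D}N_T(z).$$

*Proof.* Fix $W$ as in the definition, and put $N=\sup_{\mathbb D}N_T$.

*Step 1.* We show that for some $K_1=K_1(n,\varepsilon)$,
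$$\|Tx\|\le6\varepsilon\|x\|+K_1N|F|^{1/2}\qquad\text{whenever }|x|\le1_F.\tag{3.2}$$
Assume $|F|>0$. Let $w=(\mathcal M1_F)^{1/2}$, where $\mathcal M$ is the uncentred maximal operator over open arcs. Then $w$ is lower semicontinuous, $0<w\le1$, and $w=1$ a.e. on $F$. By Coifman and Rochberg [6],
$$\frac1{|A|}\int_Aw\le C\inf_Aw\qquad\text{for every open arc }A.$$
Here the infimum is the true infimum. To see this, apply Kolmogorov's inequality to $1_{F\cap3A}$, and note that $\sup_A\mathcal M1_{F\setminus3A}\le2\inf_A\mathcal M1_F$.

For $0<\eta<1$, put $L=\log(1/\eta)$ and $\psi=L^{-1}\log^+(w/\eta)$. Then $0\le\psi\le1$ and $\psi x=x$. Let $I_i$ be the components of the open set $\{w>\eta\}$. The maximal theorem gives $\sum|I_i|\le C\eta^{-2}|F|$. For signs $s=(s_i)$, put $\psi_s=\sum s_i\psi1_{I_i}$.

On an open arc $A$ we have $0\le\psi-\inf_A\psi\le L^{-1}w/\inf_Aw$. So the mean of $\psi-\inf_A\psi$ over $A$ is at most $C/L$. If $A$ lies in one $I_i$, then $\psi_s=\pm\psi$ on $A$. Otherwise $\inf_A\psi=0$, and the mean of $|\psi_s|=\psi$ over $A$ is at most $C/L$. Thus $\|\psi_s\|_{BMO}\le2C/L$ for every $s$.

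By (3.1), we can fix $\eta=\eta(n,\varepsilon)$ so that $\|[T,\psi_s]\|\le3\varepsilon$ for all $s$. Then
$$\|Tx\|=\|T\psi x\|\le\|\psi Tx\|+3\varepsilon\|x\|=\|\psi_sTx\|+3\varepsilon\|x\|\le\|T\psi_sx\|+6\varepsilon\|x\|.$$
Each arc $I$ has a point $z\in\mathbb D$ with $1_I\le C|I|^{1/2}|k_z|$. Hence $\|T(x1_I)\|\le CN|I|^{1/2}$. For independent random signs,
$$\mathbb E\|T\psi_sx\|^2=\sum_i\|T(x1_{I_i})\|^2\le CN^2\eta^{-2}|F|.$$
This proves (3.2).

*Step 2.* Let $x,y$ be simple functions of norm one, and let $R>1$. Let $x_j$ be the restriction of $x$ to $\{R^{j-1}<|x|\le R^j\}$, and define $y_k$ likewise. By (3.2), $\|Tx_j\|\le(6\varepsilon+K_1RN)\|x_j\|$. Therefore
$$\sum_{|j-k|\le1}|\langle Tx_j,y_k\rangle|\le18\varepsilon+3K_1RN.$$
Subtracting the terms with $|j-k|\le1$ from $\langle(T-W)x,y\rangle$ gives
$$\Big|\sum_{|j-k|\ge2}\langle(T-W)x_j,y_k\rangle\Big|\le4\varepsilon.$$
Finally, $\|x_j\|_4\le R^{j/2}\|x_j\|^{1/2}$ and $\|y_k\|_{4/3}\le R^{-(k-1)/2}\|y_k\|^{3/2}$. So for $k\ge j+2$,
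$$|\langle Wx_j,y_k\rangle|\le C_nR^{-(k-j-1)/2}(\|x_j\|^2+\|y_k\|^2).$$
The symmetric estimate holds for $j\ge k+2$, using $W^*$. For large $R=R(n,\varepsilon)$, all these terms sum to at most $\varepsilon$. Adding the three estimates proves the theorem. ∎

**Corollary 3.2.** *Given $n$ and $\varepsilon$, there is $\delta>0$, and for each $\gamma\in(0,1)$ there is $\ell>0$, with the following property. Let $T\in\mathcal S(n,\varepsilon)$, and let $b$ be inner with $|b|\le\gamma$ on $\{z\in\mathbb D:N_T(z)\ge\delta\}$. Then*
$$\|T1_{b^{-1}(A)}\|\le24\varepsilon\qquad\text{for all arcs }A\text{ with }|A|\le\ell,\tag{3.3}$$
*and $T$ is within $24\varepsilon$ of the ideal of $\mathcal S$ generated by $\Pi_b$.*

*Proof.* Take $\delta=\varepsilon/K(n+1,\varepsilon)$, and put $E=b^{-1}(A)\subset\mathbb T$. Then $T1_E\in\mathcal S(n+1,\varepsilon)$ and $N_{T1_E}\le N_T$. At points where $N_T(z)\ge\delta$, Löwner's lemma gives
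$$N_{T1_E}(z)^2\le\|T\|^2\mu_z(E)=\|T\|^2\mu_{b(z)}(A)\le\frac{2(C_n+\varepsilon)^2\ell}{1-\gamma}.$$
This is at most $\delta^2$ when $\ell$ is small. Theorem 3.1 now gives (3.3).

Since $[P,b]=\Pi_bb$, the unitary $b$ is central modulo the ideal generated by $\Pi_b$. Choose finitely many continuous $\psi_j\ge0$ on $\mathbb T$ with $\sum\psi_j^2=1$, supported in arcs $A_j$ with $|A_j|\le\ell$. Modulo the ideal, $T$ equals
$$\sum_j\psi_j(b)\,\big(T1_{b^{-1}(A_j)}\big)\,\psi_j(b).$$
By Cauchy–Schwarz and (3.3), this operator has norm at most $24\varepsilon$. ∎

## 4. The Blaschke product attached to an operator

The next lemma refines the construction in Marshall's theorem [3], in that the zeros lie in a prescribed set. We use Fekete points in place of Carleson contours.

**Lemma 4.1.** *Let $u$ be inner, let $r,\gamma\in(0,1)$, and let $\Omega\subset\{z\in\mathbb D:|u(z)|\le r\}$ be closed in $\mathbb D$. There is a $\gamma$-separated sequence in $\Omega$ whose Blaschke product satisfies $|b|\le\gamma$ on $\Omega$.*

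*Proof.* If $\Omega$ is empty, take $b=1$. Otherwise let $\Omega_n$ be increasing nonempty finite subsets of $\Omega$ with dense union. Choose $Z_n\subset\Omega_n$ to maximize
$$\gamma^{-\#Z}\prod_{\{z,w\}\subset Z,\ z\ne w}\rho(z,w),$$
where the product is over unordered pairs. Let $b_n$ be the Blaschke product of $Z_n$. Deleting a point cannot increase this quantity, so $Z_n$ is $\gamma$-separated. Adding a point cannot increase it either, so $|b_n|\le\gamma$ on $\Omega_n$. A subsequence of $(b_n)$ converges locally uniformly to a function $F$ with $|F|\le\gamma$ on $\Omega$.

We claim that $F$ is inner. Where $\rho(z,Z_n)\le1/2$, the Schwarz lemma gives $|u(z)|\le r':=(2r+1)/(2+r)<1$. Choose an integer $p$ with $(r')^p\le c_\gamma/2$. By (F4), $|u^p/b_n|\le1$ where $\rho(z,Z_n)=1/2$. Also $|b_n|\to1$ uniformly at $\mathbb T$. The maximum principle gives $|u|^p\le|b_n|$ on $\{\rho(z,Z_n)>1/2\}$. Hence $|F|\ge|u|^p$ on $\{|u|>r'\}$, and taking radial limits proves the claim.

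By Hurwitz's theorem, each zero $z$ of $F$ lies in $\Omega$ and satisfies $(1-|z|^2)|F'(z)|\ge\gamma$. Let $b$ be the Blaschke factor of $F$. Every limit in $\mathbb D$ of zeros of the $b_n$ is a zero of $F$. So (F4) gives
$$|F(z)|\ge c_\gamma\liminf_n\rho(z,Z_n)\ge c_\gamma|b(z)|.$$
The singular factor of $F$ is thus bounded below, and hence constant. So $|b|=|F|$, and $b$ has the required properties. ∎

**Lemma 4.2.** *Given $\delta,\Lambda>0$, there is $\gamma\in(0,1)$ with the following property. If $\|T\|\le\Lambda$ and $N_T\ge\delta$ on a $\gamma$-separated sequence $(z_j)$, then a single $h$ with $\|h\|_\infty\le1$ satisfies $\|T(hk_{z_j})\|\ge\delta/2$ for all $j$.*

*Proof.* Order the points by increasing modulus. For large $L$, put $I_j=\{\zeta\in\mathbb T:|\zeta-z_j|\le L(1-|z_j|)\}$. Then $\mu_{z_j}(\mathbb T\setminus I_j)\le C/L$.

For $k>j$ and $\zeta\in I_k$, we have $|1-\bar z_jz_k|\le(L+1)|1-\bar z_j\zeta|$. Hence $\mu_{z_j}(I_k)\le C_L(1-\rho(z_j,z_k)^2)$. The disjoint sets $E_j=I_j\setminus\bigcup_{k>j}I_k$ therefore satisfy
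$$\mu_{z_j}(\mathbb T\setminus E_j)\le C/L+2C_L\log(1/\gamma).$$
Choose $L$, and then $\gamma$, to make this at most $(\delta/8\Lambda)^2$.

Pick $h_j$ with $\|h_j\|_\infty\le1$ and $\|T(h_jk_{z_j})\|\ge3\delta/4$. Put $h=\sum h_j1_{E_j}$. Then $\|(h-h_j)k_{z_j}\|\le\delta/(4\Lambda)$, and the result follows. ∎

We use the paving theorem [15]: *for each $\theta>0$ there is $q$ such that, for every bounded self-adjoint matrix $G$ with zero diagonal, the index set splits into $q$ parts on each of which the compression of $G$ has norm at most $\theta\|G\|$.* The case of a countable index set follows from the finite case by compactness.

**Proposition 4.3.** *Given $n$ and $\varepsilon$, there are $\ell,K'>0$ such that each $T\in\mathcal C\cap\mathcal S(n,\varepsilon)$ has an interpolating Blaschke product $b$ with the following properties.*

* *(a) The estimate (3.3) holds, and $\operatorname{dist}(T,\langle\Pi_b\rangle)\le24\varepsilon$.*
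* *(b) $\Pi_b\in\langle T\rangle$.*
* *(c) $1-|b(m)|^2\le K'N_T(m)^2$ for all $m\in M$.*

*Proof.* Take $\delta$ from Corollary 3.2. Take $\gamma$ from Lemma 4.2 with $\Lambda=C_n+\varepsilon$, and then take $\ell$ from Corollary 3.2. Put $\Omega=\{z\in\mathbb D:N_T(z)\ge\delta\}$.

By (2.1), there is an inner $u$ with $\|T-T\Pi_u\|\le\delta/2$. Then $N_T\le\delta/2+\Lambda N_{\Pi_u}$, so (2.5) gives $\Omega\subset\{|u|\le r\}$ for some $r<1$. Let $b$ and its zeros $(z_j)$ be given by Lemma 4.1. Corollary 3.2 gives (a), because compression by $P$ maps the ideal of $\mathcal S$ generated by $\Pi_b$ into $\langle\Pi_b\rangle$.

Take $h$ from Lemma 4.2. The Gram matrix of the vectors $T(hk_{z_j})$ has norm at most $\Lambda^2C_\gamma$, and its diagonal entries are at least $\delta^2/4$. Pave its off-diagonal part. This splits the sequence into $q=q(n,\varepsilon)$ parts, on each of which
$$\Big\|Th\sum a_jk_{z_j}\Big\|^2\ge\frac{\delta^2}8\sum|a_j|^2\ge c\Big\|\sum a_jk_{z_j}\Big\|^2,\qquad c=\frac{\delta^2}{8C_\gamma}.$$
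Write $b=b_1\cdots b_q$ accordingly. The kernels at the zeros of $b_i$ span a dense subspace of the range of $\Pi_{b_i}$, so
$$c\,\Pi_{b_i}\le(TT_h\Pi_{b_i})^*(TT_h\Pi_{b_i}).\tag{4.1}$$
Ideals of C\*-algebras are hereditary, so $\Pi_{b_i}\in\langle T\rangle$. The identity $\Pi_{uv}=\Pi_u+T_u\Pi_vT_u^*$ now gives (b).

Apply $\pi_m$ to (4.1) and test on the vector $1$. By (2.3), we get $c(1-|b_i(m)|^2)\le4N_T(m)^2$. Since $1-|b(m)|^2\le\sum_i(1-|b_i(m)|^2)$, this proves (c). ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.**

*Generators.* Let $T\in J$. By (2.1), both $T_{\sigma(T)}$ and $T-T_{\sigma(T)}\in\mathcal C$ lie in $J$. By Proposition 4.3(a) and (b), the ideal $J\cap\mathcal C$ is generated by the projections $\Pi_b$ that it contains, with $b$ interpolating. This proves part 2. By (2.4), it follows that $Z(J)$ is saturated. It is closed by Proposition 2.1.

*Injectivity.* For $Y\subset M$, put $\mathcal I(Y)=\{T\in\mathcal T:\pi_m(T)=0\text{ for all }m\in Y\}$. We show that $\mathcal I(Z(J))=J$. By part 2, it suffices to show that every $T_f$ and every $\Pi_u$ in $\mathcal I(Z(J))$ belongs to $J$.

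For $x\in X$ we have $\pi_x(T)=\sigma(T)(x)$. So $Z(J)\cap X$ is the zero set of the closed ideal $\sigma(J)$ of $C(X)$. If $T_f\in\mathcal I(Z(J))$, then $f\in\sigma(J)$, and hence $T_f\in J$.

Now let $\Pi_u\in\mathcal I(Z(J))$. The set $\mathcal V$ of inner functions $v$ with $\Pi_v\in J$ is closed under multiplication. So the norm closure $B$ of $\{\bar vg:v\in\mathcal V,\ g\in H^\infty\}$ is a Douglas algebra. Since $H_{\bar vg}=H_{\bar vg}\Pi_v$, we have
$$H_f^*H_f\in J\qquad(f\in B).\tag{5.1}$$
Suppose that $u(m)=0$ for some $m\in M(B)$. Every $v\in\mathcal V$ has $|v(m)|=1$, so $\pi_m(J\cap\mathcal C)=0$. For $T\in J$ and $g\in H^\infty$, formula (2.3) gives
$$\pi_m(T)g=\pi_m(TT_g\Pi_u)1=0.$$
Thus $m\in Z(J)$. This forces $|u(m)|=1$, a contradiction. So $u$ is invertible in $B$, and $\Pi_u=H_{\bar u}^*H_{\bar u}\in J$ by (5.1).

This proves $\mathcal I(Z(J))=J$. Part 1 follows, because injective \*-homomorphisms are isometric.

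*Surjectivity.* Let $Y$ be closed and saturated, and let $m\notin Y$. We find $T\in\mathcal I(Y)$ with $\pi_m(T)\ne0$. This will show that $Z(\mathcal I(Y))=Y$.

If $m\in X$, take $f\in C(X)$ with $f(m)=1$ and $f=0$ on $Y\cap X$. Saturation gives $S_y\subset Y$ for $y\in Y$, so $T=T_f$ works.

If $m\notin X$, take an inner $u$ with $u(m)=0$. Choose a closed neighbourhood $V$ of $m$ that misses $Y$ and on which $|u|\le1/2$. Apply Lemma 4.1 to $V\cap\mathbb D$ with $\gamma=1/2$. By (F1) and (F4), the resulting $b$ has $|b(m)|\le1/2$ and has no zero on $Y$. For $y\in Y$, it has no zero on $\widehat{S_y}$, so it is invertible in the closure of $H^\infty|_{S_y}$. Its inverse has norm one, so $|b(y)|=1$. Thus $T=\Pi_b$ works.

*Part 3.* By the Chang–Marshall theorem [3; 10, Ch. IX], a Douglas algebra $B$ is generated by $H^\infty$ and the conjugates of the inner functions $v$ invertible in $B$. Moreover, $M(B)$ is the set where all these $v$ have modulus one, and $M(B)$ determines $B$. As in (5.1), the corresponding $\Pi_v$ generate $\mathcal C(B)$. So $Z(\mathcal C(B))=M(B)$, and the map is injective. If $J\subset\mathcal C$, then $J=\mathcal C(B)$ for the algebra $B$ in (5.1).

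*Part 4.* Let $J$ be the kernel of $\pi_m$. Clearly $\mathcal J(S_m)\subset J$. The saturated set $Z(J)$ contains $m$, so it contains $\widehat{S_m}=Z(\mathcal J(S_m))$. Hence $J\subset\mathcal J(S_m)$. ∎

**Proof of Theorem B.** By Proposition 2.1 applied to $T^*T$, we have $\pi_m(T)=0$ for all $m\notin\mathbb D$ if and only if $\|T(hk_z)\|\to0$ for each $h\in L^\infty$. Compact operators satisfy this condition, since $hk_z\to0$ weakly.

Conversely, assume the condition. Every sequence tending to $\mathbb T$ has a $\gamma$-separated subsequence, for any $\gamma<1$. So Lemma 4.2 shows that $N_T(z)\to0$ as $|z|\to1$. Corollary 3.2 therefore applies, for every $\varepsilon$, with $b(z)=z$. In this case $\Pi_b$ has rank one, so $T$ is compact.

Thus $\bigoplus_{m\notin\mathbb D}\pi_m$ induces a faithful unital representation of the image of $\mathcal S$ in the Calkin algebra. Such a representation preserves norms and spectra. ∎

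## 6. Connectedness of local spectra

The next lemma adapts Widom's argument [22] to $H^2(m)$, which need not carry a shift operator. Theorem A replaces the use of the shift.

**Lemma 6.1.** *Let $A=\pi_m(T_\varphi)$ act on $H^2(m)$, and let $\Gamma$ be a polygonal Jordan curve in its resolvent set. The Riesz idempotent of $A$ for $\Gamma$ is $0$ or $I$.*

*Proof.* In this proof $H^p$ means $H^p(m)$. By Theorem A(4), the representations $\pi_m^0$ and $\pi_x$, $x\in S_m$, factor through $\pi_m$. So for $\lambda$ in the resolvent set, $\psi=\varphi-\lambda$ has no zero on $S_m$, and its compression to $H_0^2$ is invertible.

Put $f=f_\lambda=(A-\lambda)^{-1}1$ and $k=(A^*-\bar\lambda)^{-1}1$. Then
$$\psi f\in1+\overline{H_0^2},\qquad\psi\bar k\in1+H_0^2.$$
We have $f(m)\ne0$, since otherwise $f$ would be a nonzero vector in the kernel of the compression of $\psi$ to $H_0^2$. The product $\psi f\bar k$ lies in $H^1\cap\overline{H^1}$, so it equals the constant $f(m)$. Hence $1/f\in H^2$ and $1/(\psi f)\in\overline{H^2}$. Both depend analytically on $\lambda$.

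Let $h\in H^2$ with $h/f\in L^2$, and put $y=(A-\lambda)^{-1}h$. Multiplying $\psi y-h\in\overline{H_0^2}$ by $1/(\psi f)$ gives $y/f-h/(\psi f)\in\overline{H_0^1}$. By (F2),
$$(A-\lambda)^{-1}h=f_\lambda P_m\Big(\frac h{(\varphi-\lambda)f_\lambda}\Big).\tag{6.1}$$
Taking $h=f_\lambda$ gives
$$\frac{df_\lambda}{d\lambda}=f_\lambda P_m\Big(\frac1{\varphi-\lambda}\Big).\tag{6.2}$$

An $L^2$-valued analytic function has a version that is analytic in $\lambda$ at almost every point, as one sees from its power series on countably many discs. So (6.2) may be read pointwise, and $f_\lambda$ has no zeros there.

Let $\chi$ be the indicator of the set where $\varphi$ lies inside $\Gamma$. Integrating $f_\lambda'/f_\lambda$ around $\Gamma$ shows that $P_m\chi$ is integer-valued, and hence constant by (F2). Then $\chi\in\overline{H^2}$ is real, so it too is constant. Thus $\varphi(S_m)$ lies on one side of $\Gamma$.

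Suppose it lies outside. The coefficient in (6.2) is then analytic inside $\Gamma$, so $f_\lambda$ and $1/f_\lambda$ extend there analytically at almost every point. By Cauchy's formula, the extensions are analytic as $H^2$-valued functions. For $h\in H^\infty$, the right side of (6.1) therefore extends as an $L^1$-valued analytic function. Its integral over $\Gamma$ vanishes, so the idempotent is $0$.

Suppose it lies inside, and fix $\lambda_0$ inside $\Gamma$. By (6.2), the logarithmic derivative of $F_\lambda=(\lambda-\lambda_0)f_\lambda$ extends analytically outside $\Gamma$ and is $O(\lambda^{-2})$ at infinity. As before, $F_\lambda$ and $1/F_\lambda$ extend as $H^2$-valued analytic functions to the exterior, including $\infty$. Formula (6.1) holds with $F_\lambda$ in place of $f_\lambda$. For $h\in H^\infty$, its right side is $-h/\lambda+O(\lambda^{-2})$ in $L^1$. So the idempotent is $I$. ∎

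**Proof of Theorem C.** If the spectrum of $T_\varphi+J$ is disconnected, some polygonal Jordan curve in the resolvent set separates it. Let $e\ne0,1$ be the corresponding Riesz idempotent in $\mathcal T/J$. By Lemma 6.1, $\pi_m(e)\in\{0,I\}$ for all $m\in Z(J)$. The function $\langle\pi_m(e)1,1\rangle$ is continuous on the connected set $Z(J)$, so it is constant. Theorem A(1) gives $e\in\{0,1\}$, a contradiction.

It remains to show that $\widehat E$ is connected in the three stated cases.

If $E=S_m$, an idempotent in the closure of $H^\infty|_E$ has $\mu_m$-integral $0$ or $1$, so it is constant. If $E$ is a maximal antisymmetric set, then $H^\infty|_E=(H^\infty+C)|_E$ is closed by Bishop's theorem and has no nonconstant idempotent. In both cases $\widehat E$ is connected, by Shilov's idempotent theorem.

Let $E$ be a $QC$ level set. By Sarason's theorem [16], a function in $L^\infty$ belongs to $QC$ if and only if it is constant on every support set. Thus $\widehat E$ is a fibre of the restriction map $M\setminus\mathbb D\to M(QC)$.

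Suppose that $\widehat E$ is covered by disjoint open subsets $U_0,U_1$ of $M\setminus\mathbb D$, and meets both. By compactness, there is $g\in QC$ equal to $1$ on $\widehat E$ and to $0$ off $U_0\cup U_1$. Then $G=g1_{U_1}$ is continuous on $M\setminus\mathbb D$. On each connected set $\widehat{S_m}$, $m\notin\mathbb D$, it takes at most two values, so it is constant there. Hence $G|_X\in QC$, and $G$ is constant on $E$. It is then constant on $\widehat E$, although it takes both values $0$ and $1$ there. This contradiction completes the proof. ∎

## 7. The corona theorem for states

**Lemma 7.1.** *Let $\tau$ lie over $m$. Let $T=T^*\in\mathcal C$, and let $f\in L^\infty(\mu_m)$ be real. If $\pi_m(T)\le P_mfP_m$, then $\tau(T)\le\int f\,d\mu_m$.*

*Proof.* Test the inequality on $ug$, with $u$ inner and $g\in H^\infty$. By (2.1), we get $\int f|g|^2d\mu_m\ge0$. Every strictly positive function in $C(X)$ has the form $|g|^2$, so $f\ge0$.

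Choose $f_k\in C(X)$ with $0\le f_k\le\|f\|_\infty$ and $f_k\to f$ in $L^4(\mu_m)$. Let $A_k=(T-T_{f_k})_+$ be the positive part. Its symbol is $(-f_k)_+=0$, so $A_k\in\mathcal C$. Since $\tau(T)\le f_k(m)+\tau(A_k)$, it suffices to prove that $\tau(A_k)\to0$.

We first show that $N_{A_k}(m)\to0$. Call a subset of $L^2(\mu_m)$ *tame* if, for every $\eta>0$, it lies within distance $\eta$ of a bounded subset of $L^4(\mu_m)$. By (2.2), every operator in the C\*-algebra generated by $P_m$ and $L^\infty(\mu_m)$ maps tame sets to tame sets.

Put $Y_k=\pi_m(T-T_{f_k})$ and $Y=\pi_m(T)-P_mfP_m\le0$. By Hölder's inequality, $Y_k-Y\to0$ uniformly on tame sets. The identity
$$Y_k^p-Y^p=\sum_{i=0}^{p-1}Y_k^i(Y_k-Y)Y^{p-1-i}$$
gives the same for all powers. Polynomial approximation then shows that $\pi_m(A_k)=(Y_k)_+\to Y_+=0$ uniformly on tame sets. The unit ball of $L^\infty$ is tame, so $N_{A_k}(m)\to0$.

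Fix $\varepsilon>0$. Approximating $t\mapsto t_+$ by a polynomial, and $T$ by an operator of finite complexity, shows that all the $A_k$ lie in one set $\mathcal S(n,\varepsilon)$. Proposition 4.3 gives Blaschke products $b_k$, with $\ell$ and $K'$ independent of $k$. Normalize them so that $b_k(m)\ge0$. By part (c) of that proposition, $b_k(m)\to1$, and hence $b_k\to1$ in $L^2(\mu_m)$.

Let $E_k\subset\mathbb T$ be the set where $b_k$ lies outside the arc of measure $\ell$ centred at $1$. Then $\mu_m(E_k)\to0$. By (3.3), $\|A_kx\|\le24\varepsilon\|x\|+\|A_k\|\,\|1_{E_k}x\|$ for $x\in H^2$. Thus
$$A_k^2\le2(24\varepsilon)^2I+2\|A_k\|^2T_{1_{E_k}}.$$
The norms $\|A_k\|$ are bounded, so $\limsup\tau(A_k^2)\le2(24\varepsilon)^2$. Since $\varepsilon$ is arbitrary, $\tau(A_k)\to0$. ∎

**Proof of Theorem D.** Let $\tau$ lie over $m$, and let $T_1,\dots,T_d\in\mathcal C$ be self-adjoint. By (F1) and (F5), it suffices to approximate the numbers $\tau(T_j)$ using a state over a point $z\in\mathbb D$ in a prescribed neighbourhood of $m$.

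Consider the convex cone in $\mathbb R^d\times L^1_{\mathbb R}(\mu_m)$ formed by the points
$$\Big(\Big(\sum_i\langle\pi_m(T_j)g_i,g_i\rangle\Big)_{j\le d},\ \sum_i|g_i|^2\Big),$$
where $(g_i)_{i\ge1}$ is a finite family in $H^\infty$. Its norm closure contains $((\tau(T_j))_j,1)$. Otherwise, the Hahn–Banach theorem would give a real linear combination $T$ of the $T_j$ and a real $f\in L^\infty(\mu_m)$ that violate Lemma 7.1.

Let $0<\varepsilon<1/2$. By the preceding paragraph, Proposition 2.1 and (F1), there are a family $(g_i)$ and a point $z\in\mathbb D$ in the prescribed neighbourhood such that, with $w=\sum|g_i|^2$,
$$\int|w-1|\,d\mu_z<\varepsilon,\qquad\Big|\sum_i\langle T_j(g_ik_z),g_ik_z\rangle-\tau(T_j)\Big|<\varepsilon\quad(j\le d).$$
Choose outer functions $F$ and $g_0$ with
$$|F|^2=\frac{1-\varepsilon}{\max(w,1)},\qquad F(z)>0,\qquad|g_0|^2=1-|F|^2w\ge\varepsilon.$$
Then $F(z)^2\ge(1-\varepsilon)e^{-\varepsilon}$, so $\int|1-F|^2d\mu_z\le2-2F(z)=O(\varepsilon)$. It follows that $\int|1-F|^2w\,d\mu_z=O(\varepsilon)$. Also $\int|g_0|^2d\mu_z\le2\varepsilon$.

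Define
$$\tau'(T)=\langle T(g_0k_z),g_0k_z\rangle+\sum_{i\ge1}\langle T(Fg_ik_z),Fg_ik_z\rangle.$$
Since $|g_0|^2+|F|^2w=1$, this is a state over $z$. The estimates above give $\tau'(T_j)-\tau(T_j)=O(\sqrt\varepsilon)$. ∎

## 8. Two constructions

### Proof of Theorem E

For $n\ge1$, call the arc $\{e^{it}:2^{-n}\le t<2^{-n+1}\}$ *block $n$*, and give it level $n$. Given an arc $I$ of level $j\ge1$ in block $n$, divide it into five equal parts. Divide the second part into $n$ equal arcs, the *left children* of $I$. Divide the fourth part into $n$ equal arcs, the *right children*. All children have level $j-1$.

Let $E$ be the union of the arcs of level $0$. Then $|E\cap I|=(2/5)^j|I|$ for each arc $I$ of level $j$. Let $L_j$ and $R_j$ be the parts of $E$ lying in the left and right children, respectively, of arcs of level $j$.

*Step 1: no support set meets all the sets $L_j$ and $R_j$.* Suppose that $S_m$ does. Then $\mu_m(L_j)>0$ and $\mu_m(R_j)>0$ for all $j$. These sets shrink to the point $1$, so $m$ lies in the fibre over $1$.

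Fix $j$. For $z\in\mathbb D$ near $m$, the numbers $\mu_z(L_j)$ and $\mu_z(R_j)$ are bounded below. Hence both sets have points within $K(1-|z|)$ of $z$, with $K$ independent of $z$.

Let $I'$ be a left child, in block $n$, of an arc of level $j$. Its distance from $R_j$ is at least $cn|I'|$. So for $\zeta\in I'$,
$$cn|I'|\le|\zeta-z|+K(1-|z|)\le(1+K)|\zeta-z|.$$
Thus for $n\ge n_0(K)$, the Poisson kernel of $z$ varies on $I'$ by a factor of at most $2$. Consequently
$$\mu_z(E\cap I')\le2(2/5)^{j-1}\mu_z(I').$$
The same holds for right children. The blocks with $n<\max(j,n_0)$ have harmonic measure tending to $0$ as $z\to1$. Hence $\mu_m(E)\le2(2/5)^{j-1}$.

Since $j$ is arbitrary, $\mu_m(E)=0$. This contradicts $\mu_m(L_1)>0$.

*Step 2: some set of antisymmetry meets all the sets $L_j$ and $R_j$.* For an arc $I$ with midpoint $\zeta_I$, put $z_I=(1-|I|)\zeta_I$. For $j\ge1$, define positive operators on $L^\infty$ by
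$$\mathbb E_jf=\sum_I\Big(\frac1{|E\cap I|}\int_{E\cap I}f\Big)1_{E\cap I},\qquad Q_jf=\sum_If(z_I)1_{E\cap I},$$
where $I$ runs over the arcs of level $j$. Since $1_I\le C|I||k_{z_I}|^2$, the mean of a nonnegative function $f$ over $E\cap I$ is at most $C_jf(z_I)$.

Let $\Sigma$ be the compact convex set of probability measures $\nu$ on $X$ with $\nu\circ\mathbb E_j=\nu$ for all $j\ge1$. It is nonempty: it contains every cluster point, as $n\to\infty$, of normalized Lebesgue measure on the part of $E$ in block $n$. Let $\nu$ be an extreme point of $\Sigma$. Then $\nu(L_j)=\nu(R_j)=1/2$, and every block has $\nu$-measure zero.

The probability measures $\nu_j=\nu\circ Q_j$ satisfy $\nu\le C_j\nu_j$, and they are carried by the fibre over $1$. Let $S$ be the closure of the union of their supports. Then $S$ meets every $L_j$ and every $R_j$.

Continuous functions on $\mathbb T$ are constant on $S$. So it suffices to show that a function $g\in H^\infty$ which is real on $S$ is constant on $S$. Put $V_j=Q_j|g|^2-|Q_jg|^2\ge0$. From
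$$\int|g-g(z)|^2d\mu_z\le2\int(\operatorname{Im}g)^2d\mu_z$$
we get $\nu(V_j)\le2\nu_j((\operatorname{Im}g)^2)=0$. Also $\mathbb E_j|g-Q_jg|^2\le C_jV_j$. Hence $g=Q_jg$ almost everywhere with respect to $\nu$. For $f\in L^\infty$, it follows that
$$\nu(g\,\mathbb E_jf)=\nu(\mathbb E_j(f\,Q_jg))=\nu(gf).$$
With $a=\nu(g)$, the measures $(1\pm t(g-a))\nu$ therefore belong to $\Sigma$ for small $t>0$. By extremality, $g=a$ almost everywhere with respect to $\nu$. Finally,
$$\nu_j(|g-a|^2)=\nu(V_j)+\nu(|Q_jg-a|^2)=0$$
for every $j$. So $g=a$ on $S$. By Step 1, $S$ lies in no support set. ∎

### The Guo–Zheng criterion fails in the closed algebra

**Proposition 8.1.** *Some $T\in\mathcal T$ satisfies (1.1) but is not a compact perturbation of a Toeplitz operator.*

*Proof.* Let $a_k=1-2^{-k}$. For $0\le t\le1$, put $v_t=\prod_{k\ge1}\phi_{a_k}^{\lfloor k^t\rfloor}$, and define the weak integral
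$$T=\int_0^1\Pi_{v_t}\,dt.$$
The projections increase with $t$, so the Riemann sums converge in norm and $T\in\mathcal C$. Since $T\ge\Pi_{v_0}$, it is not compact. Its symbol is zero, so it is not Toeplitz plus compact.

The identity $I=T_{\phi_z}T_{\phi_z}^*+k_z\otimes k_z$ gives
$$T-T_{\phi_z}^*TT_{\phi_z}=\int_0^1y_t\otimes y_t\,dt,\qquad y_t=\bar\phi_z(v_t-v_t(z))k_z.$$
The squared Hilbert–Schmidt norm of this operator is $\iint|\langle y_t,y_s\rangle|^2\,ds\,dt$. For $s<t$,
$$\langle y_t,y_s\rangle=(v_t/v_s)(z)\,(1-|v_s(z)|^2).$$
For each $p$, the function $v_s^p$ divides $v_t/v_s$ times a finite Blaschke product. Hence
$$\limsup_{|z|\to1}|\langle y_t,y_s\rangle|\le\max_{0\le r\le1}r^p(1-r^2).$$
The right side tends to $0$ as $p\to\infty$. Dominated convergence now gives (1.1). ∎
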